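\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Effective syzygies]{Effective linear syzygies
for ample polarizations---Mukai type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C20; Secondary 13D02, 14F18.}
\newcommand{\ord}[0]{{\operatorname{ord}}}
\newcommand{\length}[0]{{\operatorname{length}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newtheorem{thm-a}{Theorem}[subsection]
\newtheorem{lem-a}[thm-a]{Lemma}
\newtheorem{cor-a}[thm-a]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{say}[thm]{}
\newtheorem{say-a}[thm-a]{}

\begin{document}

\maketitle

\begin{abstract}
Let $L$ be an ample divisor on a smooth projective $n$-fold $X$.
We prove that $tK_X+mL$ has property $N_p$ for $m\geq np+O(\sqrt p)$,
where $t$ and the implied constant depend only on $n$.
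If every curve has $L$-degree at least $\mu$, then $np$ can be
replaced by $np/\mu$. This is optimal up to the factor $n$.
\end{abstract}

\section{Introduction}
Mukai's conjecture predicts that $K_X+(n+2+p)L+P$ has property $N_p$
whenever $L$ is ample and $P$ is nef. Caucci and Park \cite{cp} recently
disproved it in every dimension $n\geq 2$. In this note we ask how fast the
coefficient of $L$ must grow with $p$ if $K_X$ is replaced by a
{\em{fixed}} multiple, as Demailly and Siu did for very ampleness.
Our main result is as follows.

\begin{thm}[Effective $N_p$ theorem]\label{main}
Let $X$ be a smooth projective variety with $\dim X=n\geq 2$.
Let $L$ be an ample divisor and $P$ a nef divisor on $X$.
Let $\mu$ be a positive integer such that $L\cdot C\geq \mu$ for every
curve $C\subset X$ {\em{(}}$\mu=1$ is always allowed{\em{)}}.
There are constants $t(n)$ and $c(n)$, depending only on $n$, such that
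$t(n)K_X+mL+P$ is very ample and has property $N_p$ for all integers
$p\geq 0$ and
$$
m\geq \frac{n}{\mu}(p+1)+c(n)\sqrt{p+2}.
$$
\end{thm}

For a version with small constants on surfaces, see Theorem \ref{surf}.

\begin{rem}
The proof gives $t(n)=4n^{n+1}+1$ and $c(n)=6n^{n+2}(2n)^{n/2}$.
\end{rem}

\begin{rem}
The coefficient of $p$ cannot be smaller than $1/\mu$.
Take $X=E\times \mathbb P^{n-1}$ with $E$ an elliptic curve, and let $L$
have degree $\mu$ on both factors. Property $N_p$ implies $(p+1)$-very
ampleness (see \cite{eghp}), and on $E$ this forces $m\mu\geq p+3$.
Theorem \ref{main} falls short of this lower bound by the factor $n$.
In particular, it gives $m\geq p+O(\sqrt p)$, with the coefficient
of $p$ predicted by Mukai, only when $\mu\geq n$. We do not know whether this
holds for all $L$, and we do not expect $t(n)$ to be optimal.
\end{rem}

Ein and Lazarsfeld \cite{el} proved that $K_X+(n+1+p)A+P$ has property $N_p$
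when $A$ is very ample. Bangere and Lacini \cite{bl} treat ample and base
point free $A$. To use such results for an arbitrary ample $L$, one takes
for $A$ an adjoint divisor which is very ample by \cite{demailly},
\cite{siu}, or free by \cite{openai}. The coefficient of $K_X$ then grows
linearly with $p$, and this is so in all the published bounds for arbitrary
$(X, L)$ that we know. Theorem \ref{main} rests on the following criterion,
in which the coefficient of $B$ does not involve $p$.

\begin{thm}[Higher order embeddings and syzygies]\label{crit}
Let $X$ be a smooth projective variety with $\dim X=n\geq 2$.
Let $B$ be a divisor, $L$ an ample divisor, and $\theta\geq 0$ a rational number.
Assume that $B_k=B+\llcorner \theta k\lrcorner L$ is $k$-very ample for
$0\leq k\leq p+1$. Let $N$ be an ample divisor such that
$$
N-K_X-n^{n+1}B-n\theta(p+1)L
$$
is ample. Then $N$ is very ample and has property $N_p$.
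\end{thm}

Following Green \cite{green}, we translate $N_p$ into a vanishing statement on
a power of $X$. The use of multiplier ideals there comes from \cite{lpp},
and the use of alternating sections comes from \cite{voisin} and \cite{ely}.
The natural ideal to try is generated by interpolation determinants.
It is too singular where many points collide, even on surfaces
(cf.~\cite{scala}). We therefore distribute the points fractionally among
$n^n$ groups, and take the sum of the resulting ideals over the extremal
distributions. Linear programming duality, used as in the theory of matroid
partitions, reduces the required discrepancy estimate to an elementary
inequality for colengths.

The note is arranged as follows. In Subsection \ref{2.1} we construct the
ideal and prove Theorem \ref{crit}. In Subsection \ref{2.2} we show that
$4K_X+mL$ is $k$-very ample for $m\geq k/\mu+O(\sqrt k)$, and we deduce
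Theorem \ref{main}. That step combines the Hilbert polynomial method of
Koll\'ar \cite{kollar}, Siu \cite{siu}, and Demailly \cite{demailly}
with the automatic adjunction argument of \cite{cfhr}.
Section \ref{sec3} is an appendix containing the standard results we use.

\begin{notation}
All varieties are defined over $\mathbb C$.
We use divisors and line bundles interchangeably.
The integral part and the round-up of a real number $r$ are
$\llcorner r\lrcorner$ and $\ulcorner r\urcorner$.

A divisor $D$ is {\em{$k$-very ample}} if
$H^0(X, \mathcal O_X(D))\to H^0(Z, \mathcal O_Z(D))$ is surjective for every
subscheme $Z\subset X$ of length $k+1$.

A globally generated divisor $N$ has {\em{property $N_p$}} if the Koszul
cohomology groups $K_{i,q}(X, N)$ vanish for $i\leq p$ and $q\geq 2$.
For ample $N$, this means that $N$ is very ample and normally generated,
and that the first $p$ steps of the resolution of the section ring are linear.
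We write $M_N$ for the kernel of
$H^0(X, N)\otimes \mathcal O_X\to \mathcal O_X(N)$.

For a prime divisor $E$ over a smooth variety, $A(E)\geq 1$ is its log
discrepancy. We write $\mathcal J(\mathfrak a^c)$ for multiplier ideals.
\end{notation}

\section{Effective $N_p$ theorem}\label{sec2}

\subsection{Fractional partitions and interpolation determinants}\label{2.1}

The following estimate is used in both subsections.

\begin{lem-a}\label{colength}
Let $I$ be an ideal of finite colength on a smooth variety $Y$ of dimension
$d$, and let $\lambda$ be a positive integer. Then
$$
\length (\mathcal O_Y/I^{\lambda})\leq
\lambda^d\, \length (\mathcal O_Y/I).
$$
\end{lem-a}

\begin{proof}
We may work in $\mathbb C[[u_1, \ldots, u_d]]$ with a local monomial order.
Passing to the initial ideal $\operatorname{in}(\cdot)$ preserves colength.
The ideal $\operatorname{in}(I^\lambda)$ contains the $\lambda$-th powers of
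the monomials of $\operatorname{in}(I)$. So if
$u^\alpha\notin \operatorname{in}(I^\lambda)$, then
$u^{\llcorner \alpha/\lambda\lrcorner}\notin \operatorname{in}(I)$.
The map $\alpha\mapsto \llcorner \alpha/\lambda\lrcorner$ is
$\lambda^d$-to-one, and the claim follows.
\end{proof}

\begin{say-a}\label{arcs}
Fix $j\geq 1$ and put $S=\{1, \ldots, j\}$ and $R=\mathbb C[[z]]$.
Let $x_0, \ldots, x_j\in X(R)$ be pairwise distinct, and let $U\subset X$ be
an affine open set containing their closed points.
For $T\subset \{0, \ldots, j\}$, let $\mathcal O_T\subset R^T$ be the image of
$\mathcal O(U)\otimes R$ under evaluation at the $x_i$ with $i\in T$.
It defines a closed subscheme of $X_R$ which is finite and flat of degree
$|T|$ over $R$. We put
$$
\delta(T)=\length (R^T/\mathcal O_T), \qquad \delta(\emptyset)=0.
$$
Thus $\delta(T)$ is the least order of a determinant
$\det (f_a(x_i))_{i\in T}$ with $f_a\in \mathcal O(U)$.
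By projection, $\delta(T')\leq \delta(T)$ for $T'\subset T$.

For $g\subset S$, let $(0\cdot g)$ be the least order of $f(x_0)$, where
$f\in \mathcal O(U)\otimes R$ vanishes at $x_i$ for all $i\in g$.
We write $(0\cdot i)$ for $(0\cdot \{i\})$.
The projection $R^{g\cup \{0\}}\to R^g$ gives
\begin{equation}\label{add}
\delta(g\cup \{0\})=\delta(g)+(0\cdot g).
\end{equation}
We also have
\begin{equation}\label{sub}
\max_{i\in g}\, (0\cdot i)\leq (0\cdot g)\leq \sum _{i\in g}(0\cdot i)
\end{equation}
for $g\ne\emptyset$. The second inequality is obtained by multiplying functions
which vanish at the individual points.

For $w=(w_i)\in \mathbb R^S$, we put $w(g)=\sum _{i\in g}w_i$ and
$$
\omega(w)=\max _{g\subset S}\, \bigl(w(g)-\delta(g)\bigr).
$$
\end{say-a}

The next lemma is the heart of the argument.

\begin{lem-a}\label{key}
For every $w\in \mathbb R^S$, we have
$w(S)-n^n\omega(w)\leq \delta(S)/n$.
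\end{lem-a}

\begin{proof}
First assume that the $w_i$ are non-negative integers.
Let $I_w$ be the kernel of the evaluation map
$\mathcal O(U)[z]\to \bigoplus _{i\in S}R/z^{w_i}R$. Its cokernel is
$R^S/(\mathcal O_S+\bigoplus z^{w_i}R)$. The length of this module is the least
order of a maximal minor of a presentation matrix. Such a minor uses the columns
$z^{w_i}$ for $i$ outside some subset $g$, together with $|g|$ elements of
$\mathcal O_S$. Hence the length is
$$
\min _{g\subset S}\, \bigl(\delta(g)+w(S\setminus g)\bigr)=w(S)-\omega(w).
$$
It follows that $I_w$ has colength $\omega(w)$. We have $I_w^n\subset I_{nw}$,
and $U\times \mathbb A^1$ is smooth of dimension $n+1$.
Lemma \ref{colength} gives
$$
nw(S)-\delta(S)\leq \omega(nw)\leq n^{n+1}\omega(w),
$$
which is the claim.

The base change $z=(z')^e$ multiplies every $\delta(g)$ by $e$.
So the claim holds for non-negative rational $w$, and by continuity for
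non-negative real $w$. For general $w$, put $w_i^+=\max \{w_i, 0\}$.
Then $w(S)\leq w^+(S)$. Since $\delta$ is monotone, we also have
$\omega(w^+)\leq \omega(w)$. This completes the proof.
\end{proof}

Let $\Pi$ be the set of tuples $y=(y_g)_{g\subset S}$ of non-negative real
numbers such that
\begin{equation}\label{poly}
\sum _{g\ni i}y_g=1\quad \text{for every } i\in S, \qquad \sum _g y_g=n^n.
\end{equation}
The empty set is allowed as an index. Then $\Pi$ is a non-empty rational
polytope, and it does not depend on the points $x_i$.

\begin{cor-a}\label{vertex}
In the situation of {\em{\ref{arcs}}}, some vertex $y$ of $\Pi$ satisfies
$$
n\sum _g y_g\, \delta(g\cup \{0\})\leq \delta(S)+n\sum _{i\in S}(0\cdot i).
$$
\end{cor-a}

\begin{proof}
By linear programming duality, the minimum of $\sum y_g\delta(g)$ on $\Pi$
equals the maximum of $w(S)-n^nu$ subject to $w(g)-u\leq \delta(g)$ for all $g$.
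These constraints say that $u\geq \omega(w)$. By Lemma \ref{key}, the minimum
is at most $\delta(S)/n$. It is attained at a vertex $y$.
By (\ref{sub}) and (\ref{poly}),
$\sum y_g(0\cdot g)\leq \sum _i(0\cdot i)$. Now use (\ref{add}).
\end{proof}

\begin{say-a}\label{ideal}
Assume the hypotheses of Theorem \ref{crit}, and let $1\leq j\leq p+1$.
Put $W=X\times X^j$, with factors numbered $0, \ldots, j$.
The group $\mathfrak S_j$ permutes the last $j$ factors.
Let $\mathcal I_{0i}$ be the ideal of $\{x_0=x_i\}$, and put
$\mathcal I_\Sigma=\bigcap _{i\in S}\mathcal I_{0i}$.

For $g\subset S$, let $\mathfrak b_g\subset \mathcal O_W$ be the ideal
generated by the determinants
$$
\det \bigl(s_a(x_i)\bigr)_{i\in g\cup \{0\}}, \qquad s_a\in H^0(X, B_{|g|}).
$$
Then $\mathfrak b_g\subset \mathcal I_{0i}$ for $i\in g$.
An arc $\gamma\in W(R)$ with pairwise distinct components is a configuration as
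in \ref{arcs}. For such an arc,
\begin{equation}\label{ord}
\ord_\gamma \mathcal I_{0i}=(0\cdot i), \qquad
\ord_\gamma \mathfrak b_g=\delta(g\cup \{0\}).
\end{equation}
The first equality holds because the ideal of $x_i$ in
$\mathcal O(U)\otimes R$ is generated by the elements $f-f(x_i)$.
For the second, choose $U$ so that $B_{|g|}$ is trivial on it.
The special fiber of $\mathcal O_{g\cup \{0\}}$ is a subscheme of $X$ of length
$|g|+1$. By $|g|$-very ampleness and Nakayama's lemma,
$H^0(X, B_{|g|})$ generates $\mathcal O_{g\cup \{0\}}$ over $R$.

Take $r>0$ such that $|rL|$ is free. Take a positive integer $q$ such that
$q\theta$ and all the numbers $qy_g$, for all vertices $y$ of $\Pi$, are integral
multiples of $r$. We define
$$
\mathfrak a=\sum _{y}\ \prod _{g\subset S}\mathfrak b_g^{\, qy_g}, \qquad
\mathcal J=\mathcal J(\mathfrak a^{n/q}),
$$
where $y$ runs over the vertices of $\Pi$.
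Both ideals are $\mathfrak S_j$-invariant.

The summand corresponding to $y$ is generated by sections of a box product of
line bundles. Its $0$-th factor is $\sum _g qy_gB_{|g|}$, and its $i$-th factor
is $\sum _{g\ni i}qy_gB_{|g|}$. By (\ref{poly}), $\sum y_g|g|=j$.
So these factors become $q(n^nB+\theta jL)$ and $q(B+\theta jL)$ after we add
non-negative multiples of $rL$. Therefore,
\begin{equation}\label{gen}
\mathfrak a\otimes \Bigl(q(n^nB+\theta jL)\boxtimes
\bigl(q(B+\theta jL)\bigr)^{\boxtimes j}\Bigr)
\ \text{ is globally generated.}
\end{equation}
\end{say-a}

\begin{lem-a}\label{sandwich}
We have $\mathcal J\subset \mathcal I_\Sigma$. Moreover, let $U\subset X$ be an
affine open set, and let $h\in H^0(U^{j+1}, \mathcal I_\Sigma)$ be alternating
under $\mathfrak S_j$. Then $h\in H^0(U^{j+1}, \mathcal J)$.
\end{lem-a}

\begin{proof}
By (\ref{poly}), $\mathfrak a\subset \mathcal I_{0i}^q$ for every $i$.
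Hence $\mathcal J\subset \mathcal J(\mathcal I_{0i}^n)\subset \mathcal I_{0i}$,
because $\mathcal I_{0i}$ defines a smooth subvariety of codimension $n$.
This is the first claim.

We may assume $h\ne 0$. Take a common log resolution of $\mathfrak a$, the
$\mathfrak b_g$, and the ideals of all the diagonals of $W$.
Let $E$ be a prime divisor on it whose image meets $U^{j+1}$.
By \ref{mult}, we have to show
\begin{equation}\label{goal}
\frac nq\, \ord_E\mathfrak a<\ord_Eh+A(E).
\end{equation}
Let $\gamma=(x_0, \ldots, x_j)$ be the image in $W$ of an arc which meets $E$
transversally at a general point. The $x_i$ are pairwise distinct, and
$\ord_\gamma$ agrees with $\ord_E$ on $h$ and on all the above ideals.
Put $\sigma=\sum _{i\in S}(0\cdot i)$.
By (\ref{ord}) and Corollary \ref{vertex},
\begin{equation}\label{e1}
\frac nq\, \ord_E\mathfrak a\leq \delta(S)+n\sigma.
\end{equation}

The fiber product over the $0$-th factor of the blow-ups of the
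$\mathcal I_{0i}$ is smooth. Its exceptional divisors have simple normal crossings,
and each has log discrepancy $n$. So
$(W, \prod _i\mathcal I_{0i}^n)$ is log canonical, and thus
\begin{equation}\label{e2}
n\sigma\leq A(E).
\end{equation}

Since $h$ is alternating, it lies in
$\mathcal O(U)\otimes \bigwedge ^j\mathcal O(U)$. We substitute
$x_1, \ldots, x_j$ into its last $j$ variables. Every determinant that occurs is
divisible by $z^{\delta(S)}$, so the result is $z^{\delta(S)}f$ with
$f\in \mathcal O(U)\otimes R$. Since $h\in \mathcal I_\Sigma$, the function $f$
vanishes at $x_1, \ldots, x_j$. Evaluating at $x_0$, we obtain
\begin{equation}\label{e3}
\ord_Eh\geq \delta(S)+(0\cdot S).
\end{equation}

If $\sigma>0$, then $(0\cdot S)>0$ by (\ref{sub}), and (\ref{goal}) follows from
(\ref{e1}), (\ref{e2}), and (\ref{e3}).
If $\sigma=0$, it follows from (\ref{e1}), (\ref{e3}), and $A(E)>0$.
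\end{proof}

\begin{proof}[Proof of {\em{Theorem \ref{crit}}}]
The divisor $B=B_0$ is globally generated, and $B_1$ is very ample.
Since $N-K_X-nB_1$ is ample, Kodaira vanishing shows that $N$ is $0$-regular
with respect to $B_1$, and that $H^i(X, N)=0$ for $i>0$.
In particular, $N$ is globally generated.

Fix $1\leq j\leq p+1$ and $l\geq 1$, and put
$\mathcal L=(lN)\boxtimes N^{\boxtimes j}$ on $W$. The divisors
$$
lN-K_X-n(n^nB+\theta jL)\quad \text{and}\quad N-K_X-n(B+\theta jL)
$$
are ample. By (\ref{gen}) and Theorem \ref{nadel} (a),
$H^1(W, \mathcal L\otimes \mathcal J)=0$.

Let $\pi\colon W\to W/\mathfrak S_j$ be the quotient map.
The invariant open sets $U^{j+1}$, with $U$ affine and $N|_U$ trivial, cover $W$.
By Lemma \ref{sandwich}, the sheaves $\pi_*(\mathcal L\otimes \mathcal J)$ and
$\pi_*(\mathcal L\otimes \mathcal I_\Sigma)$ have the same alternating direct
summand. Hence the alternating part of
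$H^1(W, \mathcal L\otimes \mathcal I_\Sigma)$ is zero.
By Lemma \ref{koszul} (b), this means
$$
H^1\Bigl(X, \bigwedge\nolimits ^jM_N\otimes \mathcal O_X(lN)\Bigr)=0.
$$
By Lemma \ref{koszul} (a), $N$ has property $N_p$.
Being ample and normally generated, it is very ample.
\end{proof}

\subsection{Proof of the main theorem}\label{2.2}

In this subsection, $X$, $L$, $\mu$, and $p$ are as in Theorem \ref{main}. We put
$$
\rho=\sqrt{(2n)^n(p+2)}, \qquad a=2n\ulcorner \rho\urcorner+1.
$$
Note that $\rho>5$, so $a>10n$.
We first cut the problem of separating a finite scheme down to a curve.

\begin{lem-a}\label{cut}
Let $Z\subset X$ be a subscheme of length $\ell\leq p+2$. There is an ideal
$\mathcal J_Z\subset \mathcal I_Z$ with the following properties.
\begin{itemize}
\item[(1)] $H^i(X, \mathcal O_X(D)\otimes \mathcal J_Z)=0$ for all $i>0$,
whenever $D-(2K_X+aL)$ is ample.
\item[(2)] The scheme $V$ defined by $\mathcal J_Z$ has dimension at most one.
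\end{itemize}
\end{lem-a}

\begin{proof}
Let $\mathfrak c_q$ be the ideal generated by the sections of
$\mathcal O_X(q(K_X+aL))\otimes \mathcal I_Z^{nq}$.
If all the $\mathfrak c_q$ are zero, we put $\mathcal J_Z=0$.
Otherwise, let $\mathcal J_Z$ be the asymptotic multiplier ideal of
$\mathfrak c_\bullet$. Theorem \ref{nadel} gives (1) and
$\mathcal J_Z\subset \mathcal J(\mathcal I_Z^n)\subset \mathcal I_Z$.

Let $m\leq 2a$, and let $s\ne 0$ be a section of
$\mathcal O_X(2K_X+mL)\otimes \mathcal I_Z^{2n}$.
Take $q$ such that $|q(2a-m)L|$ is free. Then $(s)^q\subset \mathfrak c_{2q}$, so
\begin{equation}\label{self}
(s)\subset \mathcal J\bigl((s)^{1/2}\bigr)\subset \mathcal J_Z.
\end{equation}

Put $d=\dim V$ and $Q(m)=\chi(V, \mathcal O_V(2K_X+mL))$.
This is a polynomial of degree $d$ with leading coefficient at least $1/d!$.
Let $m\geq a+1$. Then $K_X+mL$ is ample by Theorem \ref{mori}.
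By (1) and Kodaira vanishing,
$$
Q(m)=h^0(X, \mathcal O_X(2K_X+mL))-
h^0(X, \mathcal O_X(2K_X+mL)\otimes \mathcal J_Z).
$$
By (\ref{self}) and Lemma \ref{colength}, for $a+1\leq m\leq 2a$ we have
$$
0\leq Q(m)\leq \length (\mathcal O_X/\mathcal I_Z^{2n})
\leq (2n)^n\ell\leq \rho^2.
$$
Suppose that $d\geq 2$, and put $e=2\ulcorner \rho\urcorner$. The integers
$a+1+ie$ with $0\leq i\leq d$ lie in the above range.
The $d$-th difference of $Q$ with step $e$ is at least $e^d$. Hence
$$
e^d\leq \sum _{i=0}^d(-1)^{d-i}\binom di Q(a+1+ie)\leq 2^{d-1}\rho^2.
$$
This contradicts $(e/2)^d\geq \rho^2$. So (2) holds.
\end{proof}

On the remaining curve we have no control of the singularities. However, the
vanishing in (1) bounds the arithmetic genus of every subcurve, and this is
enough.

\begin{lem-a}\label{very}
For $0\leq k\leq p+1$, the divisor
$$
D=4K_X+\bigl(2a+4+\llcorner k/\mu\lrcorner\bigr)L
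$$
is $k$-very ample.
\end{lem-a}

\begin{proof}
Let $Z$ have length $\ell=k+1$, and take $\mathcal J_Z$ and $V$ as in
Lemma \ref{cut}. Put $H=2K_X+(a+1)L$ and $s=\llcorner k/\mu\lrcorner+2$.
Then $D=2H+sL$ and $s\mu>\ell$. By Lemma \ref{cut} (1) and Kodaira vanishing,
\begin{equation}\label{hv}
H^1(V, \mathcal O_V(H))=0.
\end{equation}
The divisor $D-(2K_X+aL)=2K_X+(a+2+s)L$ is ample by Theorem \ref{mori}, so
$H^1(X, \mathcal O_X(D)\otimes \mathcal J_Z)=0$.
Put $I=\mathcal I_Z/\mathcal J_Z\subset \mathcal O_V$.
It suffices to prove $H^1(V, I(D))=0$, since this gives
$H^1(X, \mathcal O_X(D)\otimes \mathcal I_Z)=0$.

Suppose not. Then $\dim V=1$, and duality gives a non-zero map
$\varphi\colon I(D)\to \omega_V$. The sheaf $\omega_V$ has no non-zero subsheaf
of finite length. Hence the annihilator of the image of $\varphi$ defines a
Cohen--Macaulay curve $C\subset V$, possibly reducible and non-reduced.
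The map $\varphi$ factors through
$$
\varphi'\colon (I\cdot \mathcal O_C)(D)\to \omega_C\subset \omega_V.
$$
At each generic point of $C$, the image of $\varphi'$ is a faithful cyclic
$\mathcal O_C$-module. So $\varphi'$ is injective. Its cokernel has finite length,
because $\mathcal O_C$ and $\omega_C$ have the same length at each generic point.
The ideal $I\cdot \mathcal O_C$ has colength at most $\ell$. Therefore,
$$
D\cdot C+\chi(\mathcal O_C)-\ell\leq \chi(\omega_C)=-\chi(\mathcal O_C).
$$
On the other hand, (\ref{hv}) implies $H^1(C, \mathcal O_C(H))=0$, and so
$H\cdot C+\chi(\mathcal O_C)\geq 0$. We obtain
$$
\ell\geq D\cdot C+2\chi(\mathcal O_C)
=2\bigl(H\cdot C+\chi(\mathcal O_C)\bigr)+sL\cdot C\geq s\mu.
$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of {\em{Theorem \ref{main}}}]
Put $B=4K_X+(2a+4)L$ and $\theta=1/\mu$.
By Lemma \ref{very}, $B_k$ is $k$-very ample for $0\leq k\leq p+1$.
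Let $N=(4n^{n+1}+1)K_X+mL+P$. Then
$$
N-K_X-n^{n+1}B-n\theta(p+1)L
=\Bigl(m-n^{n+1}(2a+4)-\frac n\mu(p+1)\Bigr)L+P.
$$
Since $\rho>5$ and $n\geq 2$, we have
$$
2a+4=4n\ulcorner \rho\urcorner+6<6n\rho.
$$
So the above divisor is ample as soon as
$$
m\geq \frac n\mu(p+1)+6n^{n+2}\rho
=\frac n\mu(p+1)+c(n)\sqrt{p+2}.
$$
The divisor $K_X+B=5K_X+(2a+4)L$ is nef by Theorem \ref{mori}, and $B$ is nef.
Hence $N$ is ample as well. Theorem \ref{crit} now applies.
\end{proof}

On surfaces, Lemma \ref{very} can be replaced by the theorem of Beltrametti and
Sommese \cite{bs}, by which $K_X+(k+3)L$ is $k$-very ample for every $k\geq 0$.
Theorem \ref{crit} with $B=K_X+3L$ and $\theta=1$ then gives the following.

\begin{thm-a}\label{surf}
Let $L$ be an ample divisor and $P$ a nef divisor on a smooth projective surface
$X$. Then $9K_X+mL+P$ is very ample and has property $N_p$ for every
$m\geq 2p+27$.
\end{thm-a}

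\section{Appendix:~Multiplier ideals and Koszul cohomology}\label{sec3}

Here we state the known results used above, in the form in which we need them.
For multiplier ideals, see \cite[Chapters 9 and 11]{lazarsfeld}.

\begin{say}\label{mult}
Let $\mathfrak a\ne 0$ be an ideal on a smooth variety $Y$, let $c>0$ be rational,
and fix a log resolution of $\mathfrak a$. A function $h$ on an open set
$Y_0\subset Y$ is a section of $\mathcal J(\mathfrak a^c)$ if and only if
$$
\ord_Eh+A(E)>c\cdot \ord_E\mathfrak a
$$
for every prime divisor $E$ on the resolution whose image meets $Y_0$.
For a non-zero graded sequence of ideals $\mathfrak c_\bullet$, the ideals
$\mathcal J(\mathfrak c_q^{1/q})$ have a unique maximal member.
It is called the {\em{asymptotic multiplier ideal}} of $\mathfrak c_\bullet$.
\end{say}

\begin{thm}[Nadel, Skoda]\label{nadel}
Let $Y$ be a smooth projective variety of dimension $d$, and let
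$\mathfrak a\ne 0$ be an ideal on $Y$.

$(a)$ If $\mathfrak a\otimes \mathcal O_Y(G)$ is globally generated and
$D-K_Y-cG$ is nef and big, then
$H^i(Y, \mathcal O_Y(D)\otimes \mathcal J(\mathfrak a^c))=0$ for all $i>0$.

$(b)$ We have $\mathcal J(\mathfrak a^d)\subset \mathfrak a$.
\end{thm}

See \cite[Corollary 9.4.15 and Theorem 9.6.21]{lazarsfeld}.
The next statement follows from Mori's bound for the length of extremal rays.

\begin{thm}\label{mori}
If $L$ is an ample divisor on a smooth projective $n$-fold $X$, then
$K_X+(n+1)L$ is nef.
\end{thm}

Finally, we recall the two standard descriptions of syzygies
(see \cite{green}, \cite[Section 1]{el}, and \cite{lpp}).

\begin{lem}\label{koszul}
Let $N$ be a globally generated divisor on a smooth projective variety $X$ such
that $H^i(X, N)=0$ for all $i>0$.

$(a)$ If $H^1(X, \bigwedge ^jM_N\otimes \mathcal O_X(lN))=0$ for
$1\leq j\leq p+1$ and $l\geq 1$, then $N$ has property $N_p$.

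$(b)$ Let $F$ be a divisor on $X$, and let $W$ and $\mathcal I_\Sigma$ be as in
{\em{\ref{ideal}}}. Then
$H^i(X, \bigwedge ^jM_N\otimes \mathcal O_X(F))$ is the alternating part of
$H^i(W, (F\boxtimes N^{\boxtimes j})\otimes \mathcal I_\Sigma)$.
\end{lem}

\begin{proof}
The exterior powers of the sequence defining $M_N$ show that $K_{i,q}(X, N)$
embeds in $H^1(X, \bigwedge ^{i+1}M_N\otimes \mathcal O_X((q-1)N))$.
This gives (a).

For (b), let $\mathcal I_\Delta$ be the ideal of the diagonal of $X\times X$.
It is flat over the first factor, and the derived direct image of
$\mathcal I_\Delta\otimes (\mathcal O_X\boxtimes N)$ to that factor is $M_N$.
The variety $W$ is the fiber product of $j$ copies of $X\times X$ over the first
factor. In local coordinates, the ideals $\mathcal I_{0i}$ involve disjoint sets of
variables. So $\mathcal I_\Sigma$ is the tensor product of the $j$ pull-backs of
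$\mathcal I_\Delta$. The K\"unneth formula gives an
$\mathfrak S_j$-equivariant isomorphism
$$
H^i\bigl(W, (F\boxtimes N^{\boxtimes j})\otimes \mathcal I_\Sigma\bigr)
\simeq H^i\bigl(X, M_N^{\otimes j}\otimes \mathcal O_X(F)\bigr).
$$
Taking alternating parts gives (b).
\end{proof}

\begin{thebibliography}{CFHR}

\bibitem[BL]{bl}
P.~Bangere and J.~Lacini, Syzygies of adjoint linear series on projective
varieties, Duke Math. J. {\textbf{174}} (2025), 473--499.

\bibitem[BS]{bs}
M.~C.~Beltrametti and A.~J.~Sommese, Zero cycles and $k$-th order embeddings of
smooth projective surfaces, Symposia Mathematica XXXII, Academic Press, 1991,
33--48.

\bibitem[CFHR]{cfhr}
F.~Catanese, M.~Franciosi, K.~Hulek, and M.~Reid, Embeddings of curves and
surfaces, Nagoya Math. J. {\textbf{154}} (1999), 185--220.

\bibitem[CP]{cp}
F.~Caucci and J.~Park, Counterexamples to Mukai's conjecture on syzygies of
algebraic varieties, preprint (2026), arXiv:2612.39869.

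\bibitem[D]{demailly}
J.-P.~Demailly, Effective bounds for very ample line bundles,
Invent. Math. {\textbf{124}} (1996), 243--261.

\bibitem[EL]{el}
L.~Ein and R.~Lazarsfeld, Syzygies and Koszul cohomology of smooth projective
varieties of arbitrary dimension, Invent. Math. {\textbf{111}} (1993), 51--67.

\bibitem[ELY]{ely}
L.~Ein, R.~Lazarsfeld, and D.~Yang, A vanishing theorem for weight one syzygies,
Algebra Number Theory {\textbf{10}} (2016), 1965--1981.

\bibitem[EGHP]{eghp}
D.~Eisenbud, M.~Green, K.~Hulek, and S.~Popescu, Restricting linear syzygies:
algebra and geometry, Compos. Math. {\textbf{141}} (2005), 1460--1478.

\bibitem[G]{green}
M.~Green, Koszul cohomology and the geometry of projective varieties I, II,
J. Differential Geom. {\textbf{19}} (1984), 125--171; {\textbf{20}} (1984),
279--289.

\bibitem[K]{kollar}
J.~Koll\'ar, Effective base point freeness, Math. Ann. {\textbf{296}} (1993),
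595--605.

\bibitem[L]{lazarsfeld}
R.~Lazarsfeld, {\em{Positivity in algebraic geometry II}}, Springer, 2004.

\bibitem[LPP]{lpp}
R.~Lazarsfeld, G.~Pareschi, and M.~Popa, Local positivity, multiplier ideals,
and syzygies of abelian varieties, Algebra Number Theory {\textbf{5}} (2011),
185--196.

\bibitem[O]{openai}
OpenAI, Fujita's freeness conjecture, preprint (2026), github.com/openai/math.

\bibitem[Sc]{scala}
L.~Scala, Singularities of the isospectral Hilbert scheme, preprint (2015).

\bibitem[Si]{siu}
Y.-T.~Siu, Effective very ampleness, Invent. Math. {\textbf{124}} (1996),
563--571.

\bibitem[V]{voisin}
C.~Voisin, Green's generic syzygy conjecture for curves of even genus lying on a
$K3$ surface, J. Eur. Math. Soc. {\textbf{4}} (2002), 363--404.

\end{thebibliography}

\end{document}
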